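\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,times}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{Unique Games Can Be Approximated\\ Within a Sublogarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nearly satisfiable constraint satisfaction problems over large alphabets. We give a polynomial-time algorithm that approximates the minimum weight of violated constraints in a unique game within a factor of $O(\log^{3/4}N\,(\log\log N)^{1/4})$, where $N=nk$ for $n$ variables and $k$ labels. The previous guarantees, $O(\log n)$ and $O(\sqrt{\log n\log k})$, date from 2006, and both are logarithmic when $k=n^{\Omega(1)}$. We obtain the same improvement for the bicriteria versions of Small-Set Expansion and Balanced Partitioning, for all part sizes.

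The main tool is a localization theorem for vector-valued functions on graphs. It finds a region with small boundary on which a smooth embedding is close to a subspace of dimension $N^{o(1)}$. On this region, Gaussian rounding no longer has to pay for the size of the alphabet.
\end{abstract}

\section{Introduction}

An instance of a constraint satisfaction problem (CSP) has two natural benchmarks: the value of a random assignment, and the total weight of its constraints. Near either benchmark, large alphabets cause difficulties, because the standard analytic tools deteriorate as the alphabet grows. Makarychev, Makarychev, and Zhou~\cite{MMZ} overcame this difficulty near the first benchmark. They proved that satisfiability above average is fixed-parameter tractable for ordering CSPs, whose alphabet is as large as the number of variables.

This paper concerns the second benchmark. Suppose that all but an $\varepsilon$ fraction of the constraints can be satisfied. How few violations can an efficient algorithm guarantee? For ordering CSPs, this question is studied in~\cite{Seymour,Mak}. We study it for unique games~\cite{Khot}, the problem from which the approximation resistance of all ordering CSPs is derived~\cite{GHMRC}.

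\begin{definition}[Unique Games]
An instance consists of a loopless multigraph on $n$ variables, an alphabet $[k]$, and, for each edge $e=(a,b)$, a weight $w_e>0$ and a permutation $\pi_e$ of $[k]$. An assignment $z$ of labels to variables violates $e$ if $z(b)\ne\pi_e(z(a))$. The goal is to minimize the weight of violated edges.
\end{definition}

Trevisan~\cite{Trevisan} gave the first algorithm whose guarantee does not depend on $k$. Three further algorithms appeared in 2006. They violate the following fractions of the total weight:
\begin{itemize}
\item $O(\varepsilon\log n)$, by Gupta and Talwar~\cite{GT};
\item $O(\sqrt{\varepsilon\log k})$, by Charikar, Makarychev, and Makarychev~\cite{CMM};
\item $O(\varepsilon\sqrt{\log n\log k})$, by Chlamt\'a\v{c}, Makarychev, and Makarychev~\cite{ChMM}.
\end{itemize}
For $k=n^{\Omega(1)}$, none of these improves on the ratio $O(\log n)$, and all of them require $\varepsilon=O(1/\log n)$. The recently announced proof of the Unique Games Conjecture~\cite{UGT} rules out constant ratios. It leaves open whether the logarithmic ratio is the right one. We show that it is not.

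\begin{theorem}\label{thm:main}
There is a randomized algorithm, running in expected polynomial time, with the following guarantee. Let $N=nk$, and suppose that an optimal assignment of a unique game violates an $\varepsilon$ fraction of the total weight. Then the fraction violated by the algorithm is
\[
O\Bigl(\min\bigl\{\varepsilon\,\log^{3/4}N\,(\log\log N)^{1/4},\ \ \sqrt{\varepsilon}\,(\log N\log\log N)^{1/4}\bigr\}\Bigr).
\]
\end{theorem}

To our knowledge, this is the first sublogarithmic ratio that holds for all alphabets of polynomial size. By the second bound, the algorithm satisfies almost all constraints as soon as $\varepsilon=o(1/\sqrt{\log N\log\log N})$. We do not reach the ratio $O(\sqrt{\log n})$ that is known for constant $k$, and we do not obtain new ratios for ordering CSPs themselves.

\medskip
\noindent\textbf{Techniques.}
The algorithm of~\cite{ChMM} solves a semidefinite program (SDP) and loses two factors in rounding it. A factor $\sqrt{\log n}$ comes from the theorem of Arora, Rao, and Vazirani~\cite{ARV}. A factor $\sqrt{\log k}$ comes from using a Gaussian vector to select one of $k$ orthogonal directions.

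Arora, Barak, and Steurer~\cite{ABS} found a phenomenon with the opposite dependence on $k$: a graph with very many small Laplacian eigenvalues has a small set of low expansion (see also~\cite{OW}). They used it in a subexponential algorithm. We use it in polynomial time, to reduce the dimension of the SDP solution before the Gaussian step. Throughout the paper, we put
\[
s=\sqrt{\ln N\,\ln\ln N},
\]
and sums over $\{x,y\}$ run over unordered pairs.

\begin{theorem}[Localization]\label{thm:loc}
Let $N$ be sufficiently large, and let $\mu$ be a probability measure on a set $X$ of at most $N$ points, with $\mu(x)\ge N^{-3}$ for all $x$. Let $c_{xy}\ge0$ be symmetric weights, and let $F_x$ be unit vectors. Suppose that a function $V$ satisfies
\begin{equation}\label{eq:V}
\sum_y c_{xy}\|F_x-F_y\|^2\le V(x)\quad\text{for all }x,\qquad \sum_x V(x)\le1.
\end{equation}
Then one can find in polynomial time a function $q:X\to\bbR_{\ge0}$ with $\sum_x\mu(x)q(x)^2=1$, and a linear subspace $W$ of dimension at most $e^s$, such that
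\begin{equation}\label{eq:loc}
\sum_{\{x,y\}}c_{xy}\bigl(q(x)-q(y)\bigr)^2\le800s,\qquad
\sum_xV(x)q(x)^2\le2,\qquad
\sum_x\mu(x)q(x)^2\dist(F_x,W)^2\le\frac18.
\end{equation}
\end{theorem}

The proof applies the trace argument of~\cite{ABS} repeatedly, with Dirichlet boundary conditions, as in the theory of the spectral profile~\cite{GMT}. What is new is the accounting. Each step increases the lowest Dirichlet eigenvalue by an \emph{additive} amount, and we convert eigenvalues into cuts only once, at the end. As a result, the loss in the cut is $O(\sqrt s)$, however many steps are taken.

\medskip
\noindent\textbf{Extensions.}
The same logarithmic barrier appears in graph partitioning. For Small-Set Expansion with sets of size $n/k$, the known ratios are $O(\log n)$~\cite{Racke} and $O(\sqrt{\log n\log k})$~\cite{Bansal}. For partitioning into $k$ balanced parts, they are again $O(\log n)$~\cite{ENRS} and $O(\sqrt{\log n\log k})$~\cite{KNS}. As in~\cite{Bansal,ENRS,KNS}, we allow the size bound to be exceeded by a constant factor. Write $w(\partial S)$ for the weight of the edges with exactly one endpoint in $S$.

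\begin{theorem}\label{thm:part}
Fix $\gamma\in(0,1]$. There are randomized algorithms, running in expected polynomial time, that take a weighted graph on $n$ vertices and an integer $h\ge1$ and do the following, with $\alpha=O_\gamma(\log^{3/4}n\,(\log\log n)^{1/4})$.
\begin{enumerate}
\item[(a)] Find a nonempty set $S$ with $|S|\le(1+\gamma)h$ and
\[
\frac{w(\partial S)}{|S|}\le\alpha\min_{1\le|T|\le h}\frac{w(\partial T)}{|T|}.
\]
\item[(b)] Find a partition into parts of size at most $(1+\gamma)h$ that cuts at most $\alpha$ times the weight cut by the best partition into parts of size at most $h$.
\end{enumerate}
\end{theorem}

The relaxation used in~\cite{KNS} has integrality gap $\Omega(\log k)$. Our relaxation for part (b) follows~\cite{Bansal}. It requires unit vectors with nonnegative inner products, and our proof uses this requirement.

\medskip
\noindent\textbf{Overview.}
Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} collects definitions and elementary facts. Section~\ref{sec:lip} replaces an SDP solution by a Lipschitz embedding. Section~\ref{sec:round} proves a general rounding theorem, from which Section~\ref{sec:main} derives Theorem~\ref{thm:main}. We prove Theorem~\ref{thm:loc} in Section~\ref{sec:loc} and Theorem~\ref{thm:part} in Section~\ref{sec:part}.

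\section{Proof Overview}\label{sec:overview}

The SDP assigns a vector to each of the $N$ variable--label pairs. Different labels of one variable receive orthogonal vectors. We look for a set of pairs that has small boundary and contains exactly one label of many variables. We then fix these labels and repeat on the remaining variables. For this outline, suppose that all vectors have the same length. The set is found in three steps.

I. The SDP pays the squared distance for an edge, whereas a cut pays roughly the distance. We move every vector slightly, so that each new distance is at most $O(\sqrt{\log N})$ times the old squared distance. Call the new distances edge lengths.

II. We give each edge the conductance weight/length. The Dirichlet energy of the embedding is then its total weighted length. If the graph has at least $e^s$ eigenvalues close to the lowest one, a heat kernel finds a much smaller subset whose lowest eigenvalue is only slightly larger. We pass to this subset and repeat. When the process stops, few eigenvalues are close to the lowest one, so the embedding is close to a subspace of dimension $e^s$.

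III. Only $O(e^s)$ orthogonal vectors can be close to such a subspace. Hence each variable has only $O(e^s)$ surviving labels, and a Gaussian threshold of order $\sqrt s$ isolates one of them.

Step II costs a factor $O(\sqrt{\log N\log\log N/s})$, and step III costs a factor $O(\sqrt s)$. These two costs add, and our choice of $s$ balances them. Their sum is multiplied by the cost $O(\sqrt{\log N})$ of step I. Omitting step I gives the second bound of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

The number $N$ is only an upper bound on the number of points, so we may assume that it exceeds any fixed constant. All vectors lie in a space of dimension at most $N$. As is customary, we treat convex programs and eigenvalue problems as exactly solvable in polynomial time.

\subsection{Vector Solutions}

A family $\{u_x\}_{x\in X}$ is an \emph{$\ell_2^2$ system} if squared Euclidean distance satisfies the triangle inequality on $\{u_x:x\in X\}\cup\{0\}$. Put $m_x=\|u_x\|^2$. The triangle inequalities that involve $0$ give
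\begin{equation}\label{eq:basic}
0\le\ip{u_x}{u_y}\le\min(m_x,m_y),\qquad |m_x-m_y|\le\|u_x-u_y\|^2.
\end{equation}
Let $X^+=\{x:u_x\ne0\}$, and put $v_x=u_x/\|u_x\|$ for $x\in X^+$. We use the classical Steinhaus transform to compare normalized vectors.

\begin{lemma}\label{lem:metric}
For every $\ell_2^2$ system, one can compute a pseudometric $d$ on $X^+$ such that
\[
\frac12\|v_x-v_y\|^2\le d(x,y)\le\frac{\|u_x-u_y\|^2}{\max(m_x,m_y)}.
\]
\end{lemma}
\begin{proof}
Put $D_{xy}=\|u_x-u_y\|^2$ and $d(x,y)=2D_{xy}/(D_{xy}+m_x+m_y)$. The function $t\mapsto t/(t+m_x+m_z)$ is increasing. Also, $m_y\le D_{yz}+m_z$ and $m_y\le D_{xy}+m_x$. Therefore,
\[
d(x,z)\le\frac{2D_{xy}+2D_{yz}}{D_{xy}+D_{yz}+m_x+m_z}\le d(x,y)+d(y,z).
\]
Now put $p=\ip{u_x}{u_y}$ and $J=m_x+m_y-p$. Then $d(x,y)=D_{xy}/J=1-p/J$. By~\eqref{eq:basic}, $p\ge0$ and $J\ge\max(m_x,m_y)\ge\sqrt{m_xm_y}$. This gives the upper bound. It also gives $\ip{v_x}{v_y}\ge p/J=1-d(x,y)$, which is the lower bound.
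\end{proof}

The next definition covers both the orthogonality constraints of unique games and the size constraints of graph partitioning.

\begin{definition}\label{def:iso}
A nonnegative measure $\nu$ on $X^+$ is a \emph{Bessel measure} if $\sum_y\nu(y)\ip{a}{v_y}^2\le\|a\|^2$ for every vector $a$. Suppose that we are given $\beta>0$ and a Bessel measure $\nu_x$ for every $x\in X^+$. A point $x$ of a set $S\subset X^+$ is \emph{isolated} in $S$ if
\[
\nu_x\bigl(\{y\in S:\|v_x-v_y\|\ge\beta\}\bigr)\le\beta.
\]
We denote the set of isolated points of $S$ by $\iso(S)$.
\end{definition}

Let $\Pi$ be the orthogonal projection onto a subspace $W$. Summing the Bessel condition over an orthonormal basis of $W$ gives
\begin{equation}\label{eq:bessel}
\sum_y\nu(y)\|\Pi v_y\|^2\le\dim W.
\end{equation}

\subsection{Gaussian Thresholds}

Estimates of the following kind underlie the algorithms of~\cite{CMM,ChMM}.

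\begin{lemma}\label{lem:gauss}
Let $g$ be a standard Gaussian vector, let $a,b$ be unit vectors, and let $\tau\ge1$. Put $p=\Pr(\ip ag\ge\tau)$, and consider the events $\ip ag\ge\tau$ and $\ip bg\ge\tau$.
\begin{enumerate}
\item[(a)] Exactly one of them occurs with probability at most $3\tau p\|a-b\|$.
\item[(b)] Both occur with probability at most $p\exp(-\tau^2\|a-b\|^2/8)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\vartheta\le\frac\pi2\|a-b\|$ be the angle between $a$ and $b$, and work in a plane containing them. On a circle of radius greater than $\tau$ about the origin, the two events are arcs that differ by a rotation through $\vartheta$. A planar Gaussian has norm greater than $\tau$ with probability $e^{-\tau^2/2}$. So the probability in question is at most $(\vartheta/\pi)e^{-\tau^2/2}$. The standard tail bound $e^{-\tau^2/2}\le2\sqrt{2\pi}\,\tau p$ proves the claim.

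(b) We may assume that $a\neq-b$. If both events occur, then $\ip{a+b}{g}\ge2\tau$. This has probability $\Psi(\rho\tau)$, where $\Psi$ is the Gaussian tail function and $\rho^2=4/(4-\|a-b\|^2)\ge1+\|a-b\|^2/4$. The function $\Psi(t)e^{t^2/2}$ is decreasing, so $\Psi(\rho\tau)\le p\,e^{-(\rho^2-1)\tau^2/2}$.
\end{proof}

\section{Lipschitz Approximation of the SDP Solution}\label{sec:lip}

We need a form of the theorem of Arora, Rao, and Vazirani~\cite{ARV} in which the new vectors stay close to the old ones. The factor $\sqrt{\log N}$ is theirs. The proof below adapts the Gaussian method for Lipschitz extension, which goes back to Marcus and Pisier~\cite{MP} (see also~\cite{JL}). We regularize each Gaussian projection of the vectors, and then keep only the part of the result that is linear in the Gaussian vector.

\begin{lemma}\label{lem:lip}
Let $d$ be a pseudometric on at most $N$ points, and let $v_x$ be unit vectors with $\|v_x-v_y\|^2\le2d(x,y)$. For every $\eta\in(0,1)$, one can find in polynomial time unit vectors $F_x$ with
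\[
\|F_x-v_x\|\le\eta,\qquad\|F_x-F_y\|\le\frac{12\sqrt{\ln N}}{\eta}\,d(x,y).
\]
\end{lemma}
\begin{proof}
Put $\kappa=4\sqrt{2\ln N}/\eta$. For a standard Gaussian vector $g$, define
\[
\varphi_x(g)=\max_y\bigl(\ip{v_y}{g}-\kappa\,d(x,y)\bigr),\qquad G_x=\Exp[\varphi_x(g)\,g].
\]
By the triangle inequality, $|\varphi_x(g)-\varphi_{x'}(g)|\le\kappa\,d(x,x')$ for every $g$. Thus, for every unit vector $a$,
\[
\ip{G_x-G_{x'}}{a}\le\kappa\,d(x,x')\,\Exp|\ip ga|\le\kappa\,d(x,x').
\]
Hence $\|G_x-G_{x'}\|\le\kappa\,d(x,x')$.

Fix $x$, and let $y(g)$ attain the maximum in $\varphi_x(g)$. The function $\varphi_x$ is Lipschitz, and its gradient equals $v_{y(g)}$ almost everywhere. Gaussian integration by parts gives $G_x=\Exp\,v_{y(g)}$. Let $Z(g)$ be the maximum of $0$ and the numbers $\ip{v_y-v_x}{g}/\|v_y-v_x\|$ with $v_y\ne v_x$. Each of these numbers is a standard Gaussian, so $\Exp Z\le\sqrt{2\ln N}$. Comparing $y=y(g)$ with the candidate $x$, we obtain
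\[
\frac\kappa2\|v_y-v_x\|^2\le\kappa\,d(x,y)\le\ip{v_y-v_x}{g}\le Z(g)\,\|v_y-v_x\|.
\]
So $\|v_{y(g)}-v_x\|\le2Z(g)/\kappa$, and therefore $\|G_x-v_x\|\le2\sqrt{2\ln N}/\kappa=\eta/2$.

We have shown that the convex constraints $\|G_x-v_x\|\le\eta/2$ and $\|G_x-G_y\|\le\kappa\,d(x,y)$ are feasible. Find any solution, and put $F_x=G_x/\|G_x\|$. Normalization moves each vector by at most $\eta/2$. Since $\|G_x\|\ge1/2$, it at most doubles distances. Finally, $2\kappa\le12\sqrt{\ln N}/\eta$.
\end{proof}

\section{Rounding}\label{sec:round}

For an $\ell_2^2$ system, define two edge costs:
\[
\delta^{(1)}_{xy}=\sqrt{\ln N}\,\|u_x-u_y\|^2,\qquad
\delta^{(2)}_{xy}=\|u_x-u_y\|\bigl(\|u_x\|+\|u_y\|\bigr).
\]

\begin{theorem}\label{thm:round}
For every $\beta\in(0,1/2]$, there are a constant $C_\beta$ and a randomized algorithm, running in expected polynomial time, with the following guarantee. The input consists of:
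\begin{itemize}
\item an $\ell_2^2$ system $\{u_x\}_{x\in X}$ with $|X|\le N$ and $X^+\ne\varnothing$, and Bessel measures $\nu_x$ for $x\in X^+$;
\item symmetric edge weights $w_{xy}\ge0$ and vertex weights $\omega_x\in[1,N^2]$;
\item a choice of $\delta\in\{\delta^{(1)},\delta^{(2)}\}$, and a number $\sigma>0$ with $\sigma\ge\sum_{\{x,y\}}w_{xy}\delta_{xy}$.
\end{itemize}
Put $\Omega=\sum_x\omega_xm_x$. The algorithm returns $S\subset X^+$ such that $\iso(S)\ne\varnothing$ and
\[
w(\partial S)\le C_\beta\sqrt s\;\frac{\sigma}{\Omega}\;\omega(\iso(S)).
\]
\end{theorem}

We prove the theorem in the rest of this section, assuming Theorem~\ref{thm:loc}.

\subsection{Reduction to Unit Vectors}

Put $\eta=\beta/5\le1/10$. If $\delta=\delta^{(1)}$, let $F_x$, for $x\in X^+$, be the vectors given by Lemmas~\ref{lem:metric} and~\ref{lem:lip}. If $\delta=\delta^{(2)}$, let $F_x=v_x$. In both cases, $\|F_x-v_x\|\le\eta$, and for some constant $C'_\beta$,
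\begin{equation}\label{eq:edgecost}
|m_x-m_y|+2\min(m_x,m_y)\|F_x-F_y\|\le C'_\beta\,\delta_{xy}.
\end{equation}
Here the second term is read as $0$ if $u_x$ or $u_y$ is zero. In the first case, \eqref{eq:edgecost} follows from~\eqref{eq:basic} and the two lemmas. In the second case, it follows from $|m_x-m_y|\le\delta^{(2)}_{xy}$ and $\|u_x\|\|u_y\|\|v_x-v_y\|^2\le\|u_x-u_y\|^2$.

For $t\ge0$, put $X_t=\{x:m_x>t\}$ and
\[
K_t=w(\partial X_t)+2\sum_{\{x,y\}\subset X_t}w_{xy}\|F_x-F_y\|.
\]
Then $\int_0^\infty\omega(X_t)\,dt=\Omega$, and~\eqref{eq:edgecost} gives $\int_0^\infty K_t\,dt\le C'_\beta\sigma$. So we can find a nonempty set $Y=X_t$ with $K_t\le K/2$, where
\[
K=2C'_\beta\,\sigma\,\omega(Y)/\Omega.
\]
Divide all edge weights by $K$. For $x,y\in Y$, choose symmetric lengths $\ell_{xy}$ slightly larger than $\|F_x-F_y\|$, so that the function
\[
V(x)=\sum_{y\notin Y}w_{xy}+\sum_{y\in Y}w_{xy}\ell_{xy}
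\]
satisfies $\sum_{x\in Y}V(x)\le1$. Put $\mu(x)=\omega_x/\omega(Y)$, and note that $\mu(x)\ge N^{-3}$. It now suffices to find $S\subset Y$ such that, for the rescaled weights,
\begin{equation}\label{eq:goal}
w(\partial S)<O_\beta(\sqrt s)\,\mu(\iso(S)).
\end{equation}

\subsection{The Random Set}

Apply Theorem~\ref{thm:loc} on $Y$ with $c_{xy}=w_{xy}/\ell_{xy}$. Condition~\eqref{eq:V} holds because $\|F_x-F_y\|\le\ell_{xy}$. We obtain a function $q$ and a subspace $W$. Let $\Pi$ be the projection onto $W$. Note that $q(x)^2\le1/\mu(x)\le N^3$. Put
\[
\tau^2=\frac{32}{\beta^2}\Bigl(s+\ln\frac8\beta\Bigr),
\]
and let $p$ be the probability that a standard Gaussian is at least $\tau$. Choose independently a uniform $\theta\in[0,N^3]$, a uniform $r\in[0.6,0.8]$, and a standard Gaussian vector $g$. Define
\[
S=\bigl\{x\in Y:\ q(x)^2>\theta,\ \ \|\Pi F_x\|\ge r,\ \ \ip{F_x}{g}\ge\tau\bigr\}.
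\]

\begin{claim}\label{cl:iso}
We have $\Exp\,\mu(\iso(S))\ge p/(4N^3)$.
\end{claim}
\begin{proof}
Call $x$ \emph{good} if $\dist(F_x,W)\le1/2$. By~\eqref{eq:loc} and Markov's inequality, $\sum_{x\text{ good}}\mu(x)q(x)^2\ge1/2$. A good point has $\|\Pi F_x\|\ge\sqrt3/2>0.8$, so it belongs to $S$ with probability $p\,q(x)^2/N^3$.

Fix a good $x$ with $q(x)>0$, and condition on $x\in S$. Every $y\in S$ has $\|\Pi F_y\|\ge0.6$, and hence $\|\Pi v_y\|\ge1/2$. By~\eqref{eq:bessel}, the set of all $y$ with $\|\Pi v_y\|\ge1/2$ has $\nu_x$-measure at most $4e^s$. If $\|v_x-v_y\|\ge\beta$, then $\|F_x-F_y\|\ge\beta/2$. By Lemma~\ref{lem:gauss}(b), such a point $y$ lies in $S$ with conditional probability at most $e^{-\tau^2\beta^2/32}$. Thus the measure in Definition~\ref{def:iso} has conditional expectation at most
\[
4e^se^{-\tau^2\beta^2/32}=\beta/2.
\]
So $x$ is isolated with conditional probability at least $1/2$. Summing over good points proves the claim.
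\end{proof}

\begin{claim}\label{cl:cost}
We have $\Exp\,w(\partial S)\le pR/N^3$, where $R=7+57\sqrt s+3\tau=O_\beta(\sqrt s)$.
\end{claim}
\begin{proof}
Every $x\in Y$ lies in $S$ with probability at most $p\,q(x)^2/N^3$. So the edges that leave $Y$ contribute at most $(p/N^3)\sum_xV(x)q(x)^2\le2p/N^3$.

Now consider $x,y\in Y$. If $S$ separates them, then one of the following happens.
\begin{enumerate}
\item Exactly one of them passes the test on $\theta$, and that point passes the Gaussian test.
\item Both pass the test on $\theta$, exactly one passes the test on $r$, and that point passes the Gaussian test.
\item Both pass the test on $\theta$, and exactly one passes the Gaussian test.
\end{enumerate}
The test on $r$ separates $x$ and $y$ with probability at most $5\ell_{xy}$. By Lemma~\ref{lem:gauss}(a), the total probability of the three cases is at most
\[
\frac p{N^3}\Bigl(|q(x)^2-q(y)^2|+(5+3\tau)\,\ell_{xy}\min\bigl(q(x)^2,q(y)^2\bigr)\Bigr).
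\]
By~\eqref{eq:loc} and the definition of $V$, we have $\sum_{\{x,y\}\subset Y}w_{xy}\ell_{xy}(q(x)^2+q(y)^2)\le2$. Hence the second terms contribute at most $(5+3\tau)p/N^3$. For the first terms, the Cauchy--Schwarz inequality gives
\begin{align*}
\sum_{\{x,y\}\subset Y}w_{xy}|q(x)^2-q(y)^2|
&\le\Bigl(\sum_{\{x,y\}\subset Y}\frac{w_{xy}}{\ell_{xy}}(q(x)-q(y))^2\Bigr)^{1/2}
\Bigl(\sum_{\{x,y\}\subset Y}w_{xy}\ell_{xy}(q(x)+q(y))^2\Bigr)^{1/2}\\
&\le\sqrt{800s\cdot4}\le57\sqrt s.
\end{align*}
Adding the three contributions proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The random variable $\mu(\iso(S))-w(\partial S)/(8R)$ is at most $1$. By Claims~\ref{cl:iso} and~\ref{cl:cost}, its expectation is at least $p/(8N^3)$. So it is positive with probability at least $p/(8N^3)$. We can compute its value, and $p=e^{-O_\beta(s)}$. Hence we find a set $S$ for which it is positive after polynomially many trials in expectation. This set satisfies~\eqref{eq:goal}, and in particular $\iso(S)\ne\varnothing$.
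\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w_{\rm tot}$ be the total weight of the constraints. We solve the standard SDP with triangle inequalities~\cite{ChMM}. It has a vector $u_{a,i}$ for each variable $a$ and label $i$. These vectors form an $\ell_2^2$ system, and
\[
\sum_i\|u_{a,i}\|^2=1,\qquad\ip{u_{a,i}}{u_{a,j}}=0\quad\text{for }i\ne j.
\]
The objective is to minimize $\sum_ew_e\varepsilon_e$, where $\varepsilon_e=\sum_i\|u_{a,i}-u_{b,\pi_e(i)}\|^2$ for $e=(a,b)$. An assignment gives a feasible solution in which the chosen labels receive one fixed unit vector and all other labels receive $0$. So the optimum is at most $2\varepsilon w_{\rm tot}$.

Choose $\delta\in\{\delta^{(1)},\delta^{(2)}\}$, and put
\[
\delta_e=\sum_i\delta_{(a,i),(b,\pi_e(i))},\qquad\xi=\sum_ew_e\delta_e.
\]
For $\delta^{(1)}$, we have $\xi\le2\sqrt{\ln N}\,\varepsilon w_{\rm tot}$. For $\delta^{(2)}$, the Cauchy--Schwarz inequality gives $\delta_e\le2\sqrt{\varepsilon_e}$, and hence $\xi\le2\sqrt{2\varepsilon}\,w_{\rm tot}$. We will find an assignment that violates weight $O(\sqrt s\,\xi)$. Running the algorithm for both choices of $\delta$ then proves the theorem. If $\xi=0$, we replace it by a positive number so small that our bound is less than every edge weight.

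The algorithm labels variables in rounds and charges each round to the SDP cost that it removes, as in region growing~\cite{LR}. Let $U$ be the set of unlabeled variables, and let $E(U)$ be the set of edges with both endpoints in $U$. For $a\in U$, put
\[
\vol_U(a)=\frac\xi n+\sum_{e\in E(U):\,a\in e}w_e\delta_e.
\]
We apply Theorem~\ref{thm:round} with $\beta=1/2$ to the following input.
\begin{itemize}
\item The point set is $X=U\times[k]$. Each edge $e=(a,b)\in E(U)$ adds weight $w_e$ to each of its $k$ \emph{lifts} $\{(a,i),(b,\pi_e(i))\}$.
\item The measure $\nu_{(a,i)}$ is the counting measure on the labels of $a$ that have nonzero vectors. It is a Bessel measure because these vectors are orthogonal.
\item The vertex weights are $\omega_{(a,i)}=(n/\xi)\vol_U(a)\in[1,n+1]$, and $\sigma=\sum_{a\in U}\vol_U(a)$.
\end{itemize}
Note that $\Omega=(n/\xi)\sigma$. Let $S$ be the resulting set, and let $U'$ be the set of variables that have exactly one label in $S$. Orthogonal unit vectors are at distance $\sqrt2$. So if $(a,i)$ is isolated, then $a\in U'$. It follows that $U'\ne\varnothing$ and
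\begin{equation}\label{eq:peel}
w(\partial S)\le C_{1/2}\sqrt s\sum_{a\in U'}\vol_U(a).
\end{equation}
Give each variable in $U'$ its unique label from $S$, and remove $U'$ from $U$.

Consider an edge $e\in E(U)$ with an endpoint in $U'$. If $S$ cuts none of its lifts, then $\pi_e$ matches the labels that its two endpoints have in $S$. In this case, both endpoints lie in $U'$ and $e$ is satisfied. Thus every violated edge has a lift that is cut in the round in which the edge leaves $E(U)$. So the total violated weight is at most the sum of~\eqref{eq:peel} over all rounds.

In this sum, each variable contributes $\xi/n$ once. Each edge contributes $w_e\delta_e$ at most twice, and only in the round in which it leaves $E(U)$. Hence the violated weight is at most $3C_{1/2}\sqrt s\,\xi$. There are at most $n$ rounds.
\end{proof}

\section{Localization Theorem}\label{sec:loc}

We now prove Theorem~\ref{thm:loc}. Norms and inner products of functions on $X$ are taken with respect to $\mu$. Put
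\[
M=\lceil\log_2\ln N\rceil,\qquad\lambda=\frac{64M}{s},\qquad A=3\lambda\ln N.
\]
For large $N$, we have $M\le2\ln\ln N$, and hence $A\le400s$. Define the quadratic form
\[
Q(f)=\sum_{\{x,y\}}c_{xy}(f(x)-f(y))^2+A\sum_xV(x)f(x)^2.
\]
For a nonempty set $S\subset X$, let $H_S$ be the self-adjoint operator on $L_2(S,\mu)$ with $\ip f{H_Sf}=Q(f)$, where $f$ is extended by zero outside $S$. Let $\Lambda(S)$ be its smallest eigenvalue. Call $S$ \emph{admissible} if
\[
\Lambda(S)\le A+\lambda\ln\frac1{\mu(S)}.
\]
The set $X$ is admissible, because $Q(1)\le A$. Every admissible set has $\Lambda(S)\le2A$, because $\mu(S)\ge N^{-3}$.

\begin{lemma}\label{lem:step}
Suppose that $S$ is admissible and that $H_S$ has at least $e^s$ eigenvalues, counted with multiplicity, that are at most $\Lambda(S)+8$. Then one can find in polynomial time an admissible set $T\subsetneq S$.
\end{lemma}
\begin{proof}
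Write $H=H_S$ and $\Lambda=\Lambda(S)$. We first choose a time at which to run the heat kernel. Define
\[
I(t)=\ln\Tr e^{-t(H-\Lambda)}.
\]
This function is convex and nonincreasing, and $I(0)\le\ln N$. By assumption, $I(s/16)\ge s/2>1$. Put $t_j=js/(16M)$ for $0\le j\le M$. Since $2^{-M}\ln N\le1$, there is a $j\ge1$ with $I(t_j)\ge I(t_{j-1})/2$. Fix $t=t_j$, and write $I=I(t)$. By convexity,
\begin{equation}\label{eq:slope}
-I'(t)\le\frac{I(t_{j-1})-I(t_j)}{t_j-t_{j-1}}\le\frac{16M}{s}\,I=\frac{\lambda I}4,\qquad\text{and}\qquad\frac s2\le I\le\ln N.
\end{equation}

For $z\in S$, let $\chi_z=\mathbf 1_{\{z\}}/\sqrt{\mu(z)}$ and $\psi_z=e^{-t(H-\Lambda)/2}\chi_z$. The off-diagonal entries of $H$ are nonpositive, so $\psi_z\ge0$. The functions $\chi_z$ form an orthonormal basis, and therefore
\begin{equation}\label{eq:traces}
\sum_z\|\psi_z\|_2^2=e^I,\qquad\sum_zQ(\psi_z)=e^I\bigl(\Lambda-I'(t)\bigr).
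\end{equation}
Since $\psi_z\ge0$, we have $\|\psi_z\|_1=\ip{\chi_z}{e^{-t(H-\Lambda)/2}\mathbf 1_S}$. The operator $H-\Lambda$ is positive semidefinite, so
\begin{equation}\label{eq:l1}
\sum_z\|\psi_z\|_1^2=\bigl\|e^{-t(H-\Lambda)/2}\mathbf 1_S\bigr\|_2^2\le\mu(S).
\end{equation}

Next we truncate these functions. Put
\[
\theta_z=e^{I/2}\|\psi_z\|_1/\mu(S),\qquad f_z=\max(\psi_z-\theta_z,0).
\]
By Markov's inequality, the support of $f_z$ has measure at most $e^{-I/2}\mu(S)$. Truncation increases neither the values of a nonnegative function nor its differences, so $Q(f_z)\le Q(\psi_z)$. Also, $f_z^2\ge\psi_z^2-2\theta_z\psi_z$ pointwise. By~\eqref{eq:traces} and~\eqref{eq:l1},
\[
\sum_z\|f_z\|_2^2\ge e^I-2e^{I/2}.
\]
Together with~\eqref{eq:slope} and~\eqref{eq:traces}, this shows that some nonzero $f_z$ satisfies
\[
\frac{Q(f_z)}{\|f_z\|_2^2}\le\frac{\Lambda+\lambda I/4}{1-2e^{-I/2}}\le\Lambda+\frac{\lambda I}2.
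\]
To check the last inequality, recall that $\Lambda\le2A=6\lambda\ln N$. So, for large $N$,
\[
2e^{-I/2}\Bigl(\Lambda+\frac{\lambda I}2\Bigr)\le13\lambda e^{-s/4}\ln N\le\frac{\lambda s}8\le\frac{\lambda I}4.
\]
Let $T$ be the support of this $f_z$. Then $\Lambda(T)\le\Lambda+\lambda I/2$ and $\ln(1/\mu(T))\ge\ln(1/\mu(S))+I/2$. Hence $T$ is admissible and is a proper subset of $S$. The algorithm finds $T$ by trying every $j$ and every $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Start with $S=X$, and apply Lemma~\ref{lem:step} as long as possible. After at most $N$ steps, we reach an admissible set $S$ for which fewer than $e^s$ eigenvalues of $H_S$ are at most $\Lambda+8$, where $\Lambda=\Lambda(S)$.

Let $q$ be a unit eigenfunction of $H_S$ with eigenvalue $\Lambda$, extended by zero. We may take $q\ge0$, since $Q(|f|)\le Q(f)$. Then $Q(q)=\Lambda\le2A\le800s$. This gives the first two inequalities in~\eqref{eq:loc}.

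Let $F^1,F^2,\dots$ be the coordinate functions of the embedding $F$. Since the vectors $F_x$ have unit length, $\sum_i\|qF^i\|_2^2=1$ and
\[
\|q(x)F_x-q(y)F_y\|^2=(q(x)-q(y))^2+q(x)q(y)\|F_x-F_y\|^2.
\]
Using~\eqref{eq:V} and the inequality $2q(x)q(y)\le q(x)^2+q(y)^2$, we obtain
\begin{equation}\label{eq:excess}
\sum_i\Bigl(Q(qF^i)-\Lambda\|qF^i\|_2^2\Bigr)=\sum_{\{x,y\}}c_{xy}\,q(x)q(y)\|F_x-F_y\|^2\le\frac12\sum_xV(x)q(x)^2\le1.
\end{equation}
Let $\phi_1,\dots,\phi_D$ be orthonormal eigenfunctions of $H_S$ for the eigenvalues that are at most $\Lambda+8$. Then $D<e^s$. Let $P$ be the projection onto their span. Every function $f$ supported on $S$ satisfies $8\|f-Pf\|_2^2\le Q(f)-\Lambda\|f\|_2^2$. So~\eqref{eq:excess} gives
\[
\sum_x\mu(x)\Bigl\|q(x)F_x-\sum_{j=1}^D\phi_j(x)a_j\Bigr\|^2\le\frac18,\qquad\text{where }a_j=\sum_y\mu(y)\phi_j(y)q(y)F_y.
\]
The span $W$ of $a_1,\dots,a_D$ therefore satisfies the third inequality in~\eqref{eq:loc}.
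\end{proof}

\section{Graph Partitioning}\label{sec:part}

\subsection{Size Constraints as Bessel Measures}

Let $X$ be the vertex set of the graph, and put $N=n$. Following~\cite{Bansal}, we consider $\ell_2^2$ systems that satisfy
\begin{equation}\label{eq:spread}
\sum_y\ip{u_x}{u_y}\le h\,\|u_x\|^2\qquad\text{for all }x.
\end{equation}
By~\eqref{eq:basic}, this condition is preserved when points are deleted.

\begin{lemma}\label{lem:size}
Suppose that~\eqref{eq:spread} holds. Then the measure $\nu$ that gives mass $1/h$ to every point of $X^+$ is a Bessel measure. If $\nu_x=\nu$ for all $x$ and $\beta\le1/2$, then every set $S\subset X^+$ with an isolated point has $|S|\le(1+2\beta)h$.
\end{lemma}
\begin{proof}
The Gram matrix $\Gamma$ of the vectors $v_x$ has nonnegative entries. By~\eqref{eq:spread}, the positive vector $r=(\|u_x\|)_{x\in X^+}$ satisfies $\Gamma r\le hr$ coordinatewise. So the largest eigenvalue of $\Gamma$ is at most $h$, which is the Bessel condition for $\nu$.

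Let $x$ be isolated in $S$. The points $y$ with $\|v_x-v_y\|<\beta$ have $\ip{v_x}{v_y}>1-\beta^2/2$. By the Bessel condition with $a=v_x$, their total measure is at most $(1-\beta^2/2)^{-2}\le1+\beta$. The remaining points of $S$ have measure at most $\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:part}}

\begin{proof}
In both parts, we minimize $\sum_{\{x,y\}}w_{xy}\|u_x-u_y\|^2$ over $\ell_2^2$ systems satisfying~\eqref{eq:spread} and a normalization. We apply Theorem~\ref{thm:round} with $\beta=\gamma/2$, $\delta=\delta^{(1)}$, and the measure of Lemma~\ref{lem:size}. Every set that it returns has size at most $(1+\gamma)h$. An SDP value of zero is handled as in Section~\ref{sec:main}.

(a) Use the normalization $\sum_x\|u_x\|^2=1$. A set $T$ with $1\le|T|\le h$ gives the one-dimensional solution $u_x=\mathbf 1_T(x)/\sqrt{|T|}$, of value $w(\partial T)/|T|$. Take $\omega_x=1$ for all $x$, and let $\sigma$ be $\sqrt{\ln n}$ times the SDP value. Then $\Omega=1$, and Theorem~\ref{thm:round} gives a nonempty set $S$ with $w(\partial S)\le C_\beta\sqrt s\,\sigma|S|$, as required.

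(b) Use the normalization $\|u_x\|=1$ for all $x$. Given a partition into parts of size at most $h$, we may assign orthonormal vectors to its parts. This solution is feasible, and its value is twice the weight of the cut edges. So $\xi=\sum_{\{x,y\}}w_{xy}\delta_{xy}$ is at most $2\sqrt{\ln n}$ times the optimum.

Let $U$ be the set of vertices not yet placed in a part. For $x\in U$, put $\vol_U(x)=\xi/n+\sum_{y\in U}w_{xy}\delta_{xy}$. Apply Theorem~\ref{thm:round} to the graph induced on $U$, with $\omega_x=(n/\xi)\vol_U(x)$ and $\sigma=\sum_{x\in U}\vol_U(x)$. We obtain a nonempty set $S$ whose edges to $U\setminus S$ have weight at most $C_\beta\sqrt s\sum_{x\in S}\vol_U(x)$. Make $S$ a part, remove it from $U$, and repeat. As in Section~\ref{sec:main}, the volumes removed in all rounds add up to at most $3\xi$. So the partition cuts weight at most $3C_\beta\sqrt s\,\xi$.
\end{proof}

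For the usual formulation of $k$-Balanced Partitioning, take $h=n/k$ and $\gamma=1$ in part (b). While there are more than $k$ parts, merge the two smallest ones. This gives at most $k$ parts, each of size at most $2n/k$, and cuts no additional edges.

\begin{thebibliography}{99}

\bibitem{ABS} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for unique games and related problems. J. ACM 62(5), 2015.

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. J. ACM 56(2), 2009.

\bibitem{Bansal} N.~Bansal, U.~Feige, R.~Krauthgamer, K.~Makarychev, V.~Nagarajan, J.~Naor, and R.~Schwartz. Min-max graph partitioning and small set expansion. SIAM J. Comput. 43(2), 2014.

\bibitem{CMM} M.~Charikar, K.~Makarychev, and Y.~Makarychev. Near-optimal algorithms for unique games. STOC 2006.

\bibitem{ChMM} E.~Chlamt\'a\v{c}, K.~Makarychev, and Y.~Makarychev. How to play unique games using embeddings. FOCS 2006.

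\bibitem{ENRS} G.~Even, J.~Naor, S.~Rao, and B.~Schieber. Fast approximate graph partitioning algorithms. SIAM J. Comput. 28(6), 1999.

\bibitem{GMT} S.~Goel, R.~Montenegro, and P.~Tetali. Mixing time bounds via the spectral profile. Electron. J. Probab. 11, 2006.

\bibitem{GT} A.~Gupta and K.~Talwar. Approximating unique games. SODA 2006.

\bibitem{GHMRC} V.~Guruswami, J.~H\aa{}stad, R.~Manokaran, P.~Raghavendra, and M.~Charikar. Beating the random ordering is hard: Every ordering CSP is approximation resistant. SIAM J. Comput. 40(3), 2011.

\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. Contemp. Math. 26, 1984.

\bibitem{Khot} S.~Khot. On the power of unique 2-prover 1-round games. STOC 2002.

\bibitem{KNS} R.~Krauthgamer, J.~Naor, and R.~Schwartz. Partitioning graphs into balanced components. SODA 2009.

\bibitem{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46(6), 1999.

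\bibitem{MMZ} K.~Makarychev, Y.~Makarychev, and Y.~Zhou. Satisfiability of ordering CSPs above average is fixed-parameter tractable. FOCS 2015.

\bibitem{Mak} Y.~Makarychev. Approximation algorithms for satisfiable and nearly satisfiable ordering CSPs. arXiv:2603.30020, 2026.

\bibitem{MP} M.~B.~Marcus and G.~Pisier. Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes. Acta Math. 152, 1984.

\bibitem{OW} R.~O'Donnell and D.~Witmer. Markov chain methods for small-set expansion. Preprint, 2012.

\bibitem{UGT} OpenAI. The Unique Games Theorem. Preprint, September 2026.

\bibitem{Racke} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.

\bibitem{Seymour} P.~D.~Seymour. Packing directed circuits fractionally. Combinatorica 15(2), 1995.

\bibitem{Trevisan} L.~Trevisan. Approximation algorithms for unique games. Theory of Computing 4, 2008.

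\end{thebibliography}
\end{document}
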